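# Singular classes of three-dimensional vector fields: on a conjecture of Crovisier and Yang

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for an open and dense set of $C^1$ vector fields on a closed three-dimensional manifold, each singularity either is isolated in the chain recurrent set or belongs to a robustly transitive singular hyperbolic attractor or repeller. Crovisier and Yang obtained this conclusion far from homoclinic tangencies; we remove that assumption. The main new tool is a perturbation which turns an ergodic measure without positive exponent into a sink capturing a prescribed orbit.

## 1. Introduction

Two mechanisms are known to prevent a three-dimensional flow from being hyperbolic in a persistent way: homoclinic tangencies and Lorenz-like attractors. The latter are described by the singular hyperbolicity of Morales, Pacifico and Pujals [MPP04]. Palis [Pal05] conjectured that every vector field in dimension three is approximated by singular hyperbolic ones or by ones with a homoclinic tangency. Crovisier and Yang [CY14, CY17] proved this in the $C^1$ topology, and proposed that the second alternative is unnecessary.

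**Conjecture 1** *(Crovisier–Yang [CY17]).* Singular hyperbolic vector fields are $C^1$-dense in dimension three.

This contains Smale's problem on the $C^1$-density of hyperbolic surface diffeomorphisms. It also has a part which is specific to flows, and which is singled out in [CY17, §1.1].

**Conjecture 2** *(singular part of Conjecture 1).* For a $C^1$-generic three-dimensional vector field, every non-trivial chain recurrence class containing a singularity is a singular hyperbolic attractor or repeller.

The conclusion was known for robustly transitive classes [MPP04], for fields with finitely many sinks and sources [MP03], for classes with a dominated splitting [GY18, CY17], and hence far from homoclinic tangencies [CY17]. Without such hypotheses, even the exclusion of singularities with complex eigenvalues is left open in [CY17].

In this paper we prove Conjecture 2. We do not prove Conjecture 1, but what remains of it concerns only classes without singularities. The analogue of our result fails in dimension four [BLY13].

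## 2. Precise statements

Let $M$ be a closed Riemannian three-manifold and $\mathcal X^1(M)$ the space of $C^1$ vector fields. All perturbations are measured in the $C^1$ norm, and *generic* means belonging to a dense $G_\delta$ set. The flow of $X$ is $\varphi_t$. A *critical element* $\gamma$ is a singularity or a periodic orbit; if it is hyperbolic, $\gamma_Y$ is its continuation for $Y$ near $X$. A periodic saddle is *dissipative* if the product of its multipliers has modulus less than $1$.

We write $x\dashv y$ if, for every $\varepsilon>0$, there are points $x_0=x,\dots,x_n=y$, $n\ge1$, and times $t_i\in[1,2]$ with $d(\varphi_{t_i}(x_i),x_{i+1})<\varepsilon$. This relation is closed, also with respect to the vector field. The *chain recurrence class* $C(\gamma)$ is the set of $x$ such that $\gamma\dashv x\dashv\gamma$. It is *non-trivial* if $C(\gamma)\ne\gamma$. It is *Lyapunov stable* if it has arbitrarily small forward invariant neighborhoods.

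The *linear Poincaré flow* $\psi_t$ is the orthogonal projection of $D\varphi_t$ to the planes $X(x)^\perp$ over regular points. An invariant splitting $E\oplus F$ for $D\varphi_t$ or $\psi_t$ is *dominated* if, at some fixed positive time, the image of each unit vector of $E(x)$ is at most half as long as that of each unit vector of $F(x)$. A transitive attractor is *singular hyperbolic* if $D\varphi_t$ has a dominated splitting $E^{ss}\oplus E^{cu}$ on it, uniformly contracts $E^{ss}$, and uniformly expands area in $E^{cu}$. Repellers are defined using $-X$.

**Main Theorem.** *There is an open and dense set $\mathcal O\subset\mathcal X^1(M)$ such that, for $X\in\mathcal O$, each singularity is hyperbolic and either is isolated in the chain recurrent set, or belongs to a robustly transitive singular hyperbolic attractor or repeller.*

Thus, for $X\in\mathcal O$, removing finitely many isolated singularities and singular hyperbolic attractors and repellers from the chain recurrent set leaves a compact set without singularities. The dichotomy of [CY14] takes the following stronger form.

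**Corollary 1.** *Every $X\in\mathcal X^1(M)$ is approximated by robustly singular hyperbolic fields, or by fields in $\mathcal O$ having a homoclinic tangency in a chain recurrence class without singularities.*

**Corollary 2.** *The fields having a singularity with a non-real eigenvalue in a non-trivial chain recurrence class form a nowhere dense set. In particular, so do the fields with a Shilnikov loop.*

The proof also applies to periodic orbits.

**Corollary 3.** *For generic $X$, every Lyapunov stable chain recurrence class containing a critical element is a hyperbolic or singular hyperbolic attractor.*

## 3. Lyapunov stability *vs* domination

A generic $X$ has the following properties.

1. It is Kupka–Smale, and each class containing a periodic orbit is the homoclinic class of that orbit. If $\sigma$ is a singularity with $\dim W^u(\sigma)=1$, then $C(\sigma)$ is trivial or Lyapunov stable [CY20, Proposition 2.1].
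2. If $C(\gamma)$ is Lyapunov stable, then $C(\gamma)=\overline{W^u(\gamma)}$, and $W^u(\gamma_Y)\subset C(\gamma_Y)$ for *every* $Y$ near $X$ (same reference).
3. Two singularities in the same class remain so for every $Y$ near $X$. Indeed this is a closed condition, and the boundary of a closed set is nowhere dense.
4. If $\psi$ has a dominated splitting on the regular part of a non-trivial class, then $D\varphi$ has one on the class [CY17, Theorem A]. The class is then a singular hyperbolic attractor or repeller if it contains a singularity [GY18, Theorem C], and is hyperbolic otherwise ([AR03]; see [CY17, §1.2]).

Everything therefore reduces to the next statement.

**Theorem 1** *(Domination on Lyapunov stable classes).* *For generic $X$, if $\gamma$ is a critical element and $C(\gamma)$ is non-trivial and Lyapunov stable, then $\psi$ has a dominated splitting on $C(\gamma)\setminus\operatorname{Sing}(X)$.*

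*Proof of the Main Theorem and of the corollaries.* Let $X$ be generic and let $\sigma$ be a singularity. If $C(\sigma)$ is trivial, any class of a nearby field which comes close to $\sigma$ stays in a small neighborhood of $\sigma$, hence equals $\{\sigma_Y\}$.

Otherwise $\sigma$ is a saddle, and after possibly reversing time, $\dim W^u(\sigma)=1$. By item 1, Theorem 1 and item 4, $C(\sigma)$ is singular hyperbolic and Lyapunov stable. For an open and dense set of fields, such a class is a robustly transitive attractor [CY20, Theorem A]. So the conclusion holds in a neighborhood of every generic field.

Corollary 1 follows by applying the dichotomy of [CY14, CY17] inside $\mathcal O$, since a singular hyperbolic set contains no homoclinic tangency. Corollary 2 follows because singularities of non-trivial robustly transitive sets have real eigenvalues [MPP04]. Corollary 3 follows from Theorem 1 and item 4. ∎

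To prove Theorem 1, we assume that there is no domination and send an orbit of $W^u(\gamma)$ to a sink, contradicting item 2. This kind of contradiction is used by Gan and Yang [GY18]. It is also used by Potrie [Pot10], who obtains domination for Lyapunov stable homoclinic classes of diffeomorphisms containing a suitably dissipative periodic orbit.

Our class is not known to contain any periodic orbit. A volume argument only provides an invariant measure with non-positive mean divergence. When that measure is not hyperbolic we use the following result.

**Theorem 2** *(Capture by a sink).* *Let $Y$ be a $C^\infty$ Kupka–Smale field. Let $\mu$ be an ergodic measure which has no positive Lyapunov exponent and is not supported on a critical element. Suppose that $\gamma$ is a critical element, $x\in W^u(\gamma)\setminus\gamma$, and $x\dashv z$ for all $z\in\operatorname{supp}\mu$. Then $Y$ is approximated by fields $Z$ for which $W^u(\gamma_Z)$ meets the basin of a periodic sink.*

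Mañé's ergodic closing lemma [Man82] and Franks' lemma produce a sink near $\operatorname{supp}\mu$. Capturing an orbit raises two further difficulties.

- The basin may be tiny, and creating the sink deflects the orbit we want to capture. We recover that orbit when it first enters the support of the perturbation, and steer it with a long sequence of connections. Successive connections at shrinking scales appear, for another purpose, in X. Wang [Wan18].
- These connections must not destroy the sink. We therefore need a closed orbit whose points are far apart compared with the jumps used to close it.

Theorem 1 is deduced from Theorem 2 in Section 5. Theorem 2 is proved in Sections 6 and 7.

## 4. Perturbation tools

We use three known results.

**(H) Hayashi's connecting lemma** [Hay97, WX00, Wen02]. *Let $z$ be a regular non-periodic point of $Y$, let $D$ be a transverse disc through $z$ with Euclidean coordinates, and let $\varepsilon>0$. There are $T,\rho>1$, $\varepsilon'>0$ and a neighborhood $D'$ of $z$ in $D$ with the following property. Let $B\subset D'$ be a closed round disc, and let $Z$ be $\varepsilon'$-close to $Y$ on a neighborhood of the tube $\Delta=\varphi^Z_{[0,T]}(B)$. Suppose that the forward orbit of $x\notin\Delta$ and the backward orbit of $y\notin\Delta$ meet the concentric disc $\rho^{-1}B$. Then an $\varepsilon$-perturbation of $Z$ supported in $\Delta$ puts $y$ on the forward orbit of $x$.*

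This is the local, or "perturbation box", form of the lemma [BC04, Théorème 2.1]. Nothing is required of $Z$ away from $\Delta$, because the perturbation is built only from the holonomies along $\Delta$ and the ordered list of passages of the two orbits through $B$.

**(BC) Connecting lemma for pseudo-orbits** ([BC04], in the version for flows used in [GY18, CY17]). *If $Y$ is Kupka–Smale and $x\dashv y$ are regular points, there are fields $Y_n\to Y$ with orbit segments whose endpoints tend to $x$ and $y$.*

**(K) Katok's theorem for flows with singularities.** *Let $Y$ be $C^\infty$ and let $\mu$ be a non-singular ergodic measure with one negative and one positive exponent. Then $\mu$ is a weak limit of measures on periodic orbits of the chain recurrence class containing $\operatorname{supp}\mu$.*

Indeed $\mu$ lifts, through a continuous semiconjugacy, to an irreducible topological Markov flow ([BCLLY26, Main Theorem and Theorem 1.5]; see also [LL26]). The image of that flow lies in one class, and the lift is a limit of periodic measures.

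**Lemma 1.** *Let $Y$ be Kupka–Smale, $x\in W^u(\gamma)\setminus\gamma$, and let $z$ be a regular point with $x\dashv z$. There are $Y_n\to Y$ and continuations $x_n\to x$ in $W^u(\gamma_{Y_n})$ whose forward orbits contain points $z_n\to z$. If $z\in W^s(\gamma')\setminus\gamma'$ for a critical element $\gamma'$, one can instead obtain $x_n\in W^s(\gamma'_{Y_n})$.*

*Proof.* We may assume that $z$ is not on the forward orbit of $x$. Then $\varphi_1(x)\dashv z$. Apply (BC) to these two points, and then (H) at $\varphi_1(x)$, in a tube avoiding $z$ and the closure of the backward orbit of $x$. For the last assertion, unless $x$ already lies in $W^s(\gamma')$, apply (H) once more at $z$. ∎

A connection between a one-dimensional unstable manifold and a two-dimensional stable manifold can be restored, after any small perturbation, by a small push in a flow box. So, while keeping such a connection, we may make a field $C^\infty$, linearize it near a singularity, linearize the return map near a periodic orbit, or replace a transition map near a point by its affine part. All these perturbations are arbitrarily small.

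We next express the absence of domination through Mañé's rotation argument [Man82]. Along a non-periodic regular orbit segment $I=\varphi_{[0,\tau]}(x)$, take a parallel orthonormal frame of the normal bundle. In this frame $\psi$ solves $v'=A(t)v$, with $\|A\|\le\|\nabla X\|$. Let $J$ be the rotation by $\pi/2$, and let $\vartheta^s(t)\in\mathbb R$ be the angle of a solution of $v'=(A+sJ)v$ with initial angle $\vartheta_0$. We call $I$ *$\varepsilon$-flexible* if
$$\vartheta^{\varepsilon}(\tau)-\vartheta^{-\varepsilon}(\tau)>\pi\quad\text{for every }\vartheta_0 .$$
This is an open condition on the field and on $x$.

**Lemma 2.** *Let $W$ be a union of regular non-periodic orbits containing no $\varepsilon$-flexible segment. Then $\psi$ has a dominated splitting on $\overline W\setminus\operatorname{Sing}(X)$.*

*Proof.* The angles solve $\vartheta'=F(t,\vartheta)+s$, where $F$ is $\pi$-periodic and uniformly Lipschitz in $\vartheta$. On a segment of $W$, choose $\vartheta_0$ violating flexibility. By comparison, $\vartheta^\varepsilon-\vartheta^{-\varepsilon}\le\pi$ along the whole segment.

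By Gronwall's inequality, two ordered solutions whose parameters differ by at least $\varepsilon/2$, in the same order, are a uniform distance $c>0$ apart one time unit later. So, for $t\ge1$, the projective interval $I_t=[\vartheta^{-\varepsilon/2}(t),\vartheta^{\varepsilon/2}(t)]$ has length at most $\pi-2c$, and $\psi_1$ sends it into $I_{t+1}$, at distance at least $c$ from the endpoints.

Taking limits of longer and longer segments gives such cones along the full orbit of every regular point of $\overline W$. The cone criterion yields a dominated splitting along each orbit, with uniform constants. Its uniqueness gives invariance and continuity. ∎

Suppose that $Y$ is smooth and $I$ is $\varepsilon$-flexible. In tubular coordinates $(t,v)$ around $I$, let $P=\chi(t)\,b(|v|/r)\,Jv$. Here $b$ is a fixed bump function, and $0\le\chi\le1$ vanishes at the ends of $I$ and equals $1$ except very near them. For small $r$, the norm of $P$ is bounded by a universal constant $C_0\ge1$. The fields $Y+sP$ preserve $I$, and:

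**(F)** *As $s$ runs through $[-\varepsilon,\varepsilon]$, the image of any line under the linear holonomy of $Y+sP$ along $I$ turns by more than $\pi$. For each of these fields, $I$ is $2\varepsilon$-flexible.*

The last assertion follows by comparison, since $|s\chi|\le\varepsilon$.

## 5. Dissipation in a class without domination

We prove Theorem 1, assuming Theorem 2. Suppose that $\Lambda=C(\gamma)$ contradicts it. By item 2, there is a neighborhood $\mathcal U$ of $X$ such that
$$W^u(\gamma_Y)\subset C(\gamma_Y)\quad\text{for all }Y\in\mathcal U.\tag{R}$$
In particular, no orbit of $W^u(\gamma_Y)$ converges to an attracting set disjoint from $\gamma_Y$.

Fix $\varepsilon$ so that $\mathcal U$ contains the ball of radius $10C_0\varepsilon$ around $X$. By Lemma 2, some orbit $\Gamma\subset W^u(\gamma)\setminus\gamma$ has an $\varepsilon$-flexible segment $I$. Let $\mathcal U_1$ be an open neighborhood of $X$, of diameter less than $\varepsilon$, in which this segment persists on a continuation $\Gamma_Y\subset W^u(\gamma_Y)$.

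If $\Lambda$ contains a singularity $\sigma$, we take $\gamma=\sigma$. Reversing time if necessary and using item 1, we may then assume $\dim W^u(\sigma)=1$. The next two lemmas concern this case, in which $\Gamma$ is a separatrix.

**Lemma 3.** *There is no $Y\in\mathcal U_1$ such that $\Gamma_Y$ lies in the stable manifold of a dissipative periodic saddle.*

*Proof.* Suppose $\Gamma_Y\subset W^s(q)$ for such a saddle $q$, and drop the subscripts.

*Step 1: a cycle.* Take Kupka–Smale fields $Y_n\to Y$. Their separatrices contain points tending to $q$, and by (R) these points are chain related to $\sigma_{Y_n}$. Using (BC), we modify the $Y_n$ so that they have orbit segments whose endpoints tend to $q$ and $\sigma$.

Fix small closed adapted neighborhoods $V_q$ and $V_\sigma$. Keep only the part of each segment which ends at the first entry in $V_\sigma$ and starts at the last previous visit to $V_q$. These parts avoid a fixed neighborhood of $\overline\Gamma=\{\sigma\}\cup\Gamma\cup q$. Indeed, near a point of $\Gamma\setminus V_\sigma$, orbits enter the interior of $V_q$ before meeting $V_\sigma$. Near $\Gamma\cap\partial V_\sigma$, they come from the interior of $V_\sigma$.

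We may therefore multiply $Y_n-Y$ by a fixed cut-off function vanishing near $\overline\Gamma$. Shrinking $V_q$ and $V_\sigma$ gives a diagonal sequence $Y_n\to Y$, with $Y_n=Y$ near $\overline\Gamma$, whose segments accumulate first on a point of $W^u(q)\setminus q$ and then on a point of $W^s(\sigma)\setminus\{\sigma\}$. Unless these points lie on the same orbit, apply (H) at both, in tubes disjoint from $\overline\Gamma$.

After an arbitrarily small perturbation, we may thus assume that $\Gamma\subset W^s(q)$ and that $W^u(q)$ meets $W^s(\sigma)$ transversely. We also make $Y$ smooth, with return map $(x,y)\mapsto(\lambda_sx,\lambda_uy)$ near $q$.

*Step 2: a tangency.* The normal section at the beginning of $I$ contains points $z_n\in W^u(q)$ converging to $\Gamma$, whose backward orbits avoid a fixed thin tube around $I$. In the section at the end of $I$, the manifold $W^s(q)$ contains a curve through $\Gamma$. By (F), for large $n$, the image of $z_n$ turns by more than $\pi$ around $\Gamma$ as $s$ varies. For some $s\in[-\varepsilon,\varepsilon]$ it therefore lies on that curve.

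The field $Y+sP$ has a homoclinic orbit of $q$. This orbit follows $I$ closely, so it has a $2\varepsilon$-flexible segment. Apply (F) to this segment, in a thinner tube disjoint from $\overline\Gamma$, to make the homoclinic intersection tangent. We still have $\Gamma\subset W^s(q)$, and the total perturbation is less than $4C_0\varepsilon$.

*Step 3: a sink.* This is the classical unfolding of a dissipative tangency [PT93]. Scale the coordinates so that the tangency orbit goes from $(0,1)$ to $(1,0)$. Make the transition map affine, and add a small translation:
$$(x,1+w)\longmapsto(1+ax+bw,\ cx+\lambda_u^{-k}).$$
Composing with $k$ returns near $q$ gives
$$(x,w)\longmapsto\big(\lambda_s^k(1+ax+bw),\ c\lambda_u^kx\big).$$
Since $|\lambda_s\lambda_u|<1$, for small $w_0$ and large $k$ this affine map sends the rectangle $\{|x|\le2|\lambda_s|^k,\ |w|\le w_0\}$ into its interior. The rectangle is thus in the basin of a sink, and it contains the point $(0,1)\in W^u(q)$.

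Finally, push $\Gamma$ so that it reaches the section at height $y=\lambda_u^{-i}$, with $i$ very large. After $i$ returns it is in the rectangle. This contradicts (R). ∎

**Lemma 4.** *Every singularity of $\Lambda$ has positive divergence.*

*Proof.* We first recall the unfolding of a homoclinic loop, following Shilnikov [Shi65]. Consider a singularity with one-dimensional unstable manifold. After rescaling time, its eigenvalues are $1,-\alpha,-\beta$ with $0<\alpha<\beta$, or $1,-\alpha\pm i\omega$, in which case we put $\beta=\alpha$. By genericity $\alpha\ne1$ and $\alpha+\beta\ne1$.

Suppose that a separatrix is homoclinic, and make the field smooth and locally linear. In the real case we may assume that the loop arrives along the weak stable axis. Indeed, once it avoids the strong stable manifold, its distance to that axis is $o(r)$ at distance $r$ from the singularity, so a $C^1$-small push puts it on the axis.

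Use coordinates $(x,y)$ on an entry section, where $\{x=0\}$ is the local stable manifold and the loop passes through the origin. For $x>0$, the passage to the exit section is
$$(x,y)\mapsto(x^\alpha,\,yx^\beta)\qquad\text{or}\qquad(x,y)\mapsto x^\alpha e^{i(y-\omega\log x)}.$$
We make the transition $H$ from the exit to the entry section linear, and unfold the loop by adding a translation $(m,0)$. Call the return map $F$. The separatrix lands at $(m,0)$, and the Jacobian of $F$ is a constant times $x^{\alpha+\beta-1}$.

Suppose that $\alpha<1$ and, in the real case, that $H$ does not send the first axis to $\{x=0\}$. Choose a small $x_0>0$. In the complex case, choose it so that the first coordinate of $F(x_0,0)$ vanishes when $m=0$. For $m'\in[0,2]$, take $m$ so that this coordinate equals $m'x_0$. With $\xi=x/x_0$, on a fixed small rectangle around $(1,0)$,
$$F(\xi,y)=\Big(m'+x_0^{\alpha-1}\big(g(\xi,y)+o(1)\big),\ o(1)\Big).$$
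The errors tend to zero in $C^1$ as $x_0\to0$. The function $g$ is a non-zero multiple of $\xi^\alpha-1$ or of $\xi^\alpha\sin(y-\omega\log\xi)$, so $g(1,0)=0$ and $\partial_\xi g(1,0)\neq0$. The graph transform gives:

(∗) *$F$ has a saddle fixed point $q$. Its unstable manifold crosses $\{\xi=0\}$ transversely. Its local stable manifold is a graph over the $y$-side of the rectangle, lies near $\xi=1$, and depends continuously on $m'$.*

Now let $\sigma'\in\Lambda$ have negative divergence.

*Case $\dim W^u(\sigma')=1$.* Then $\sigma'$ satisfies the same assumptions as $\sigma$, so we may suppose $\sigma'=\sigma$. Here $\alpha+\beta>1$. By Lemma 1 we make $\Gamma$ a loop.

- If the eigenvalues are real, use (F) to make $H$ send the first axis to $\{x=0\}$. Then
$$F(x,y)=(m+byx^\beta,\ cx^\alpha+dyx^\beta).$$
Fix $c'>2^\alpha|c|$. Since $m^{\alpha+\beta}=o(m)$, for small $m>0$ the rectangle $[m/2,2m]\times[-c'm^\alpha,c'm^\alpha]$ is mapped into its interior. The separatrix lands in it, contradicting (R).
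- If they are complex and $\alpha>1$, the same holds for $[m/2,2m]\times[-m,m]$.
- If they are complex and $\alpha<1$, the saddle in (∗) is dissipative and $\Gamma$ lands at $(\xi,y)=(m',0)$. For some $m'\in[0,2]$ this point lies in $W^s(q)$, contradicting Lemma 3.

*Case $\dim W^u(\sigma')=2$.* For $-X$, the singularity has a one-dimensional unstable manifold and $\alpha+\beta<1$. Create a loop by Lemma 1, and apply (∗). In the original time direction, $q$ is dissipative and $W^u(\sigma')$ meets $W^s(q)$ transversely. This persists for a nearby Kupka–Smale field. By (R) and item 3, we have $x\dashv\sigma'\dashv q$ for $x\in\Gamma$. Lemma 1 now gives $\Gamma\subset W^s(q)$, contradicting Lemma 3. ∎

*End of the proof of Theorem 1.* We treat the singular and non-singular cases together. Choose $\eta>0$ such that $\mathcal U_1$ contains the ball of radius $4C_0\eta$ around $X$. Take a $C^\infty$ Kupka–Smale field $Y$ within $\eta$ of $X$. By Lemma 4 and upper semicontinuity of the class, we can choose it so that every singularity of $C(\gamma_Y)$ has positive divergence.

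If $\gamma_Y\dashv z$, then $z\in C(\gamma_Y)$. For regular $z$, this follows from Lemma 1, from (R) for the fields $Y_n$, and from closedness of $\dashv$. For singular $z$ it follows by taking limits. Hence the endpoints of $\varepsilon''$-pseudo-orbits starting in $C(\gamma_Y)$ form open neighborhoods which are forward invariant under $\varphi_1$ and shrink to the class as $\varepsilon''\to0$.

If every invariant measure on the class had positive mean divergence, some $\varphi_n$ would strictly expand volume on one of these neighborhoods, which is impossible. So the class supports an ergodic measure $\mu$ with
$$\int\operatorname{div}Y\,d\mu\le0 .$$
It is not supported on a singularity, and the integral is the sum of its two normal exponents. By Theorem 2 and (R), either $\mu$ is periodic, or it has a positive exponent and hence a negative one. Using (K) in the second case, we find a periodic saddle $q\subset C(\gamma_Y)$ with mean divergence less than $\eta$. By Lemma 1, an arbitrarily small smooth perturbation gives $\Gamma\subset W^s(q)$.

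Take tubular coordinates around $q$, isometric to first order along $q$, in which $W^s_{loc}(q)$ is a line subbundle. Add the field $-\eta' b(|v|/r)v$, where $r$ is small and $\eta'\in[\eta,2\eta]$ is chosen to keep $q$ hyperbolic. Its size is at most $2C_0\eta$. It is tangent to $W^s_{loc}(q)$ and points towards $q$, so $\Gamma$ still converges to $q$. The mean divergence on $q$ is now negative. By (R), $q$ is not a sink, so it is a dissipative saddle. In the singular case this contradicts Lemma 3.

If $\gamma$ is periodic, make the intersection of $W^u(\gamma)$ with $W^s(q)$ transverse and pass to a nearby generic field. By (R) and item 1, the homoclinic class of $q$ contains $W^u(\gamma)$, and therefore a flexible segment. So some transverse homoclinic orbit of $q$ has an $\varepsilon$-flexible segment. After smoothing, (F) makes it a tangency, and Step 3 of Lemma 3 creates a sink whose basin meets $W^u(q)$. If $q\ne\gamma$, these perturbations can be chosen to preserve the transverse connection from $\gamma$ to $q$. By the inclination lemma the basin meets $W^u(\gamma)$, contradicting (R). ∎

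## 6. Separated closing of non-hyperbolic measures

We turn to Theorem 2. Fix $\varepsilon>0$, a $\mu$-typical point $z_0$, and a transverse disc $D$ through $z_0$ of diameter less than $1$. Let $T,\rho,D'$ be given by (H). Choose an open disc $\Sigma$ centered at $z_0$, with closure in the interior of $D'$, such that $\varphi_{[-1,T+2]}(\overline\Sigma)$ is an embedded flow box. We take it disjoint from the closure of the backward orbit of $x$.

The measure $\mu$ induces a finite transverse measure on $D$. By Fubini's theorem, the radius of $\Sigma$ can be chosen so that $\log d(\cdot,\partial\Sigma)$ is integrable for it. Its normalized restriction $\nu$ to $\Sigma$ is ergodic and aperiodic for the first return map $f$. We write $y_t=f^t(y)$.

The return time is integrable, and the $C^2$ norm of $\varphi_t$ grows at most exponentially. So there is a function $L\ge1$, with $\log L\in L^1(\nu)$, such that $f^{\pm1}$ are smooth on $B(y,1/L(y))\subset\Sigma$, with first and second derivatives bounded by $L(y)$. Singularities play no further role.

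The largest exponent of $\nu$ is zero: if it were negative, recurrence would give an attracting periodic orbit carrying $\nu$. For $\delta>0$, the usual construction of Lyapunov norms [BP07] provides a measurable function $\ell\ge L$, with $\ell(y_{\pm1})\le e^\delta\ell(y)$, and the following properties.

- **(P1)** The norm $\|v\|_y=\sup_{t\ge0}e^{-\delta t}|Df^t(y)v|$ satisfies $|v|\le\|v\|_y\le\ell(y)|v|$. On $B(y,1/\ell(y))$, the map $f$ is $e^{2\delta}$-Lipschitz from $\|\cdot\|_y$ to $\|\cdot\|_{y_1}$.
- **(P2)** If both exponents vanish, the same holds for $f^{-1}$, with its own norms.
- **(P3)** If the exponents are $-\lambda<0$ and $0$, let $e^s,e^c$ be unit Oseledets vectors at $y$. The sine of their angle is at least $1/\ell(y)$. For $t\in\mathbb Z$, both $|Df^te^c|$ and $e^{\lambda t}|Df^te^s|$ lie between $e^{-\delta|t|}/\ell(y)$ and $e^{\delta|t|}\ell(y)$.

**Proposition** *(Separated closing).* *For every small $\delta>0$ there is $K\ge1$ with the following property. For each $\kappa>0$, there are $j>1/\kappa$ and $j$-periodic sequences of points $o_u\in\Sigma$, radii $s_u>0$ and norms $\|\cdot\|_u$ such that:*

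*(a) The discs $B(o_u,s_u)\subset\Sigma$, $0\le u<j$, are pairwise disjoint, and some $o_u$ belongs to $\operatorname{supp}\mu$.*

*(b) We have $|\cdot|\le\|\cdot\|_u\le Ke^{\delta j}|\cdot|$. On $B(o_u,s_u)$, the map $f$ is smooth and $e^{2\delta}$-Lipschitz from $\|\cdot\|_u$ to $\|\cdot\|_{u+1}$, except once per period, where the constant is $Ke^{2\delta}$.*

*(c) If the jump $J_t=|f(o_{t-1})-o_t|$ is non-zero, then $\|\cdot\|_t\le K|\cdot|$ and*
$$J_t\,e^{-4\delta(u-t)}\le\kappa\,s_u\quad\text{for all }u\ge t.$$

We need three lemmas. Parallelograms are dilated about their centers, and $\operatorname{inr}$ denotes the radius of the largest concentric round disc they contain. The first lemma is Pugh's linear lemma [PR83] in the plane.

**Lemma 5.** *Given $A_1,A_2,\dots\in GL(2,\mathbb R)$ and $\kappa',\eta>0$, there are $N$ and a parallelogram $Q$ with rational vertices such that any two points of $Q$ are joined by a sequence $\zeta_0,\dots,\zeta_N$ in $(1+\eta/2)Q$ with $|A_k(\zeta_k-\zeta_{k-1})|\le\kappa'\operatorname{inr}(A_kQ)$.*

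*Proof.* Steps may be zero, so we can pass to a subsequence. If $\|A_k\|\|A_k^{-1}\|$ is bounded, take a square and many equal steps.

Otherwise, assume that this quantity tends to infinity and that the most contracted directions converge to the horizontal. Fix $N_0>4/\kappa'$. For $Q=[-1,1]\times[-s,s]$, choose $v_k\in\partial Q$ with $|A_kv_k|=\operatorname{inr}(A_kQ)$. For small $s$, the first $N_0$ vectors $v_k$ are, up to sign, close to $(0,s)$ in the norm defined by $Q$. With $s$ fixed, we can choose $N_0$ later ones close to $(1,0)$.

The difference of two points of $Q$ is a combination of the averages of these two groups, with coefficients at most $3$ in modulus. Adding its $2N_0$ terms in order gives a path close to an L-shaped path in $Q$. The inequalities leave room to make $Q$ rational. ∎

The second lemma is a variant of the counting argument behind the ergodic closing lemma.

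**Lemma 6.** *Let $Q$ be a parallelogram and $\eta=1/10$. Almost every $y$ belongs to arbitrarily small homothetic copies $Q'$ of $Q$ such that the first return of $y$ to the interior of $(1+\eta)Q'$ lies in $Q'$.*

*Proof.* Otherwise there is a compact set $E$ of positive measure on which this fails below some fixed scale. Take an open set $U\supset E$ with $\nu(U)<2\nu(E)$. Tile the plane by half-open cells $(1+\eta)Q'$, so small that those meeting $E$ lie in $U$. Let $W$ be the union of the layers $(1+\eta)Q'\setminus Q'$. Averaging over translations of the tiling, we may assume $\nu(U\cap W)\le\nu(U)/5$.

The first return map to a cell preserves $\nu$ and sends $E\cap Q'$ into the layer. Hence $\nu(E)\le2\nu(U\cap W)<\frac45\nu(E)$, a contradiction. ∎

The third lemma concerns closest returns. Put $r_n(y)=\min_{1\le k\le n}|y_k-y|$.

**Lemma 7.** *(i) For each $\delta>0$ there is $p>0$ such that, for all $n$, the set*
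$$E_n=\{y:\ r_n(y_t)\ge e^{-\delta t}r_n(y)\text{ for all }t\ge0\}$$
*has measure at least $p$.*

*(ii) For $H\ge1$ and $0<\eta<1/2$, let $\mathcal M(y)$ be the largest cardinality of an $\eta r_n(y)$-separated subset of $\{y_1,\dots,y_n\}\cap \overline B(y,Hr_n(y))$. Then $\int\mathcal M\,d\nu\le c(H)\log(1/\eta)$, where $c(H)$ is independent of $n$ and $\eta$.*

*Proof.* (i) Recall that if $h$ is measurable and $h\circ f-h$ is bounded above by an integrable function, then this difference has integral zero and $h(y_t)/t\to0$.

We have $r_n(y_1)\le L(y)r_n(y)$; when $r_n(y)\ge1/L(y)$, this holds because $\Sigma$ has diameter less than $1$. So $h(y)=\min_{t\ge0}(\log r_n(y_t)+\delta t)$ is finite. Outside $E_n$ we have $h\circ f-h=-\delta$, and on $E_n$ we have $h\circ f-h\le\log L$. Therefore $\int_{E_n}(\delta+\log L)\,d\nu\ge\delta$, which bounds $\nu(E_n)$ from below.

(ii) Choose nested maximal $2^{-k}$-separated subsets $S_k$, $k\ge0$, of $\{y_0,\dots,y_{2n}\}$. Put $\beta(z)=2^{-k}$ for the first $k$ such that $z\in S_k$. For $0\le i\le n$, write $r^i=r_n(y_i)$ and choose $k$ with $\eta r^i/6<2^{-k}\le\eta r^i/3$.

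The points counted by $\mathcal M(y_i)$ are within $2^{-k}$ of distinct points $z\in S_k\cap B(y_i,2Hr^i)$. Those with $\beta(z)>r^i$ are $r^i$-separated, so their number is bounded in terms of $H$. The others satisfy
$$\beta(z)\le r^i\le6\beta(z)/\eta,\qquad|z-y_i|\le2Hr^i.$$
Since $|y_i-y_{i'}|\ge\min(r^i,r^{i'})$ for $i\ne i'$, a given $z$ occurs for a bounded number of indices $i$ in each dyadic range of $r^i$. Thus $\sum_{i=0}^n\mathcal M(y_i)\le c(H)(n+1)\log(1/\eta)$. Integrate this inequality. ∎

*Proof of the Proposition.* Let $G=\{\ell\le K\}$, with $K$ chosen below independently of $\kappa$. We first describe a construction common to the two possible Lyapunov spectra.

We will fix a typical point $y$, a parallelogram $Q$, a number $\eta>0$, and finitely many *jump times* $t$ with $y_t\in G$. Call the first of these times $a$ and the last $b$. Then, along a sequence $R\to0$, we will find:

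- a translate $Q_R$ of $RQ$ containing $y$, and $j\ge1$, such that $y_j\in Q_R$ while $y_1,\dots,y_{j-1}$ avoid the interior of $(1+\eta)Q_R$;
- points $\zeta_{a-1}=y_j,\ \zeta_a,\dots,\zeta_b=y$ in $(1+\eta/2)Q_R$, with $\zeta_t=\zeta_{t-1}$ unless $t$ is a jump time.

As $y$ is not periodic, $j\to\infty$. Set $o_u=f^u(\zeta_u)$ for $a\le u\le b$, set $o_u=y_u$ for $b\le u<a+j$, and extend periodically. Define
$$d_u=\min_{u<u'<a+j}|o_u-o_{u'}|,\qquad \iota_u=\operatorname{inr}(Df^u(y)Q_R).$$
For $a\le u\le b$, the points $o_u$ converge to the distinct points $y_u$, and $f^u$ is asymptotically affine on $(1+\eta)Q_R$. For $u'>b$, the point $o_{u'}=f^u(y_{u'-u})$ is outside the image of the interior of $(1+\eta)Q_R$. So, for small $R$,
$$d_u\ge\eta\,\iota_u/3,\qquad J_u\le2|Df^u(y)(\zeta_u-\zeta_{u-1})|\qquad(a\le u\le b).\tag{1}$$

We claim that it suffices to obtain, for every jump time $t$,
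$$J_te^{-4\delta(u-t)}\le\kappa\,d_u/3\qquad(t\le u<a+j).\tag{2}$$
Indeed, (2) implies $J_te^{-4\delta(u-t)}\le\kappa|o_u-o_{u'}|/3$ whenever $t\le u<u'<t+j$. Only the case $u'=k+j$, with $a\le k<t$, needs comment. There, (1) bounds the distance below by a constant times $R$, while $J_t=O(R)$. This settles all $u-t$ beyond a bound independent of $R$. For the remaining $u$, the two points have distinct limits $y_u$ and $y_k$.

For $a\le u<a+j$, take $\|\cdot\|_u=\|\cdot\|_{y_u}$. Let $s_u$ be the minimum of $1/(2\ell(y_u))$ and one third of the distance from $o_u$ to the other points of the cycle. Then (a) holds, since $o_b=y_b$. Property (b) follows from (P1) and $y_a\in G$; the exceptional step replaces the norm at $y_{a+j}$ by the norm at $y_a$. Property (c) follows from the previous paragraph, from $\ell(y_u)\le Ke^{\delta|u-t|}$, and from $J_t\to0$. This proves the claim.

*First case: both exponents vanish.* Choose $K$ with $\nu(G)>0$, and let $\eta=1/10$. Take $y$ satisfying Lemma 6 for all rational parallelograms. Apply Lemma 5 to the matrices $Df^t(y)$, where $t$ runs over the positive times with $y_t\in G$. The two lemmas give the data of the construction, with $J_t\le2\kappa'\iota_t$.

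Let $t$ be a jump time and $u\ge t$. By (P2), the map $f^{t-u}$ is $Ke^{3\delta(u-t)}$-Lipschitz on $B(y_u,K^{-2}e^{-4\delta(u-t)})$. For small $R$ it follows that
$$d_u\ge\frac{\eta}{3K}\,\iota_t\,e^{-4\delta(u-t)}.$$
For $u\le b$, this comes from (1) and the bound on $Df^{t-u}(y_u)$. For $u>b$, a closer point $y_{u'}$ would pull back to within $\eta\iota_t/3$ of $y_t$. Then $y_{u'-u}$ would be interior to $(1+\eta)Q_R$, although $0<u'-u<j$. Taking $\kappa'=\kappa\eta/(18K)$ gives (2).

*Second case: the exponents are $-\lambda$ and $0$.* Assume $\delta<\lambda/3$. Take $p$ from Lemma 7, and $K$ with $\nu(G)>1-p/4$. For $y\in G$, put $|\alpha e^s+\beta e^c|_*=\max(|\alpha|,|\beta|)$. Then $|v|/2\le|v|_*\le K|v|$, so
$$R_0:=\min_{1\le k\le n}|y_k-y|_*\in[r_n(y)/2,\ Kr_n(y)].$$

Divide $(R_0,2R_0]$ into $m$ equal intervals. Suppose that each contains a value $|y_k-y|_*$ with $1\le k\le n$. Using alternate intervals, we find at least $m/2$ returns within $4Kr_n(y)$ of $y$ which are $r_n(y)/(2Km)$-separated. By Lemma 7(ii), this happens on a set of measure $O(\log m/m)$. Fix $m$ making this measure less than $p/4$, and put $\eta=1/(2m)$.

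For each $n$, the points of $E_n\cap G$ having an empty interval form a set of measure at least $p/2$. Fix a typical $y$ which lies in infinitely many of these sets. For each corresponding $n$, let $R$ be the lower endpoint of an empty interval. Let $Q_R$ be the $|\cdot|_*$-ball of radius $R$ around $y$, and let $j\le n$ be the first return time to it. These have the required return property, and $R\le2Kr_n(y)\to0$.

Write $y_j-y=\alpha e^s+\beta e^c$. As jump times, take $N$ negative times of visit to $G$ and one large positive such time $b$. At each negative jump time subtract $\beta e^c/N$, and at time $b$ subtract $\alpha e^s$. The path stays in $Q_R$. With $w_t=|Df^t(y)e^c|$, we get
$$J_t\le2Rw_t/N\quad(t<0),\qquad J_b\le2KRe^{-(\lambda-\delta)b}.\tag{3}$$

Below, $c$ denotes positive constants independent of $N$, $b$ and $n$, and $n$ is taken large once $N$ and $b$ are fixed. For $u\ge0$ we have
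$$|o_u-y_u|\le2KRe^{-(\lambda-\delta)u},\qquad r_n(y_u)\ge e^{-\delta u}R/(2K),$$
the second inequality because $y\in E_n$. Beyond an index $u_0$ independent of $N$ and $b$, the first bound is at most half the second. Take $b\ge u_0$ and use (1) for $u<u_0$. Since $j\le n$, we obtain
$$d_u\ge cRe^{-\delta u}\qquad(0\le u<a+j).\tag{4}$$

Now let $t$ be a negative jump time. For $t\le u\le0$, property (P3) gives $|Df^u(y)e^s|\ge w_u/K^2$ and $w_u\ge w_te^{-\delta(u-t)}/K$. The sine of the angle at $y_u$ is at least $e^{-\delta(u-t)}/K$. By (1),
$$d_u\ge cRw_te^{-2\delta(u-t)}.\tag{5}$$
This also holds for $u\ge0$, by (4) and $w_t\le Ke^{\delta|t|}$. Finally, (3) and (5) give (2) at the negative jump times when $N$ is large, while (3) and (4) give it at $t=b$ when $b$ is large. ∎

## 7. Capture by a sink

We finish the proof of Theorem 2. Choose a small $\theta\in(0,1/(4\rho))$, then $\delta\le\theta/8$, and let $K$ be given by the Proposition. Choose $\varepsilon_1\in(0,1/4)$ small in terms of $\varepsilon$, $\delta$ and $K$. Apply the Proposition with $\kappa<\varepsilon_1/(4K^2)$, small enough that $K^2e^{-\delta j}<1/4$.

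*Creating the sink.* Modify $Y$ inside $\varphi_{(-1,0)}(\Sigma)$ to obtain a smooth field $Z$ whose return map is $g=h_2\circ h_1\circ f$, where:

- $h_1$ is supported in the discs $B(o_t,J_t/\varepsilon_1)$, sends $f(o_{t-1})$ to $o_t$, and satisfies $\|Dh_1-\mathrm{Id}\|\le\delta/K$;
- $h_2$ is supported in discs $B(o_u,r)$, with $r$ as small as we wish. It moves points radially towards $o_u$, and is the homothety of ratio $e^{-\theta}$ near $o_u$.

These maps are generated by cut-off constant and radial fields, of sizes $O(\varepsilon_1)$ and $O(\theta)$. Hence we may assume $\|Z-Y\|_{C^1}<\varepsilon$. The points $o_u$ form a periodic orbit of $g$. By (b) and (c), its derivative over one period has norm at most $Ke^{(3\delta-\theta)j}<1$, so it is a sink.

Let $P_u$ be the smallest closed disc centered at $o_u$ which contains the support discs around $o_u$. The field $Z-Y$ is supported in $S=\bigcup_u\varphi_{[-1,0]}(P_u)$.

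*Reaching the support.* By (a), the interior of $S$ meets $\operatorname{supp}\mu$. Lemma 1 gives $Y_n\to Y$ and continuations $x_n\in W^u(\gamma_{Y_n})$ whose forward orbits enter $S$. Put $Z_n=Y_n+(Z-Y)$, so that $Z_n\to Z$. The fields $Y_n$ and $Z_n$ agree outside $S$, so the $Z_n$-orbit of $x_n$ also reaches $S$.

Every $Z$-orbit in $S$ continues to one of the discs $P_u$. After passing to a subsequence, the $Z_n$-orbits of $x_n$ therefore contain points converging to some $o_t+v_t\in P_t$. If $v_t=0$ we are done, so assume $v_t\ne0$.

*A pseudo-orbit converging to the sink.* For $u\ge t$, define
$$o_{u+1}+v_{u+1}=g(o_u+e^{-\theta}v_u).\tag{6}$$
On $B(o_u,s_u)$, the map $h_1$ is $e^\delta$-Lipschitz for $\|\cdot\|_u$, and $h_2$ does not increase the distance to $o_u$ in any norm. So, as long as the points involved stay in these discs,
$$\|v_{u+1}\|_{u+1}\le e^{-5\delta}\|v_u\|_u,\tag{7}$$
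with an extra factor $K$ once per period. Since $K\le e^{\delta j}$, this gives
$$|v_u|\le\|v_u\|_u\le Ke^{-4\delta(u-t)}\|v_t\|_t\le s_u/4 .$$
If $|v_t|\le J_t/\varepsilon_1$, the last inequality follows from (c) and the choice of $\kappa$. If $|v_t|\le r$, it holds provided $r$ was chosen small enough. The same bound holds for $|f(o_{u-1}+e^{-\theta}v_{u-1})-f(o_{u-1})|$, and $J_u\le s_u/4$. By induction, the points never leave the discs.

Over a full period, (7) and (b) give
$$|v_{u+j}|\le K^2e^{-4\delta j}|v_u|<|v_u|/4 .\tag{8}$$
Consider the closed discs $B_u=\overline B(o_u+v_u,|v_u|/2)\subset B(o_u,s_u)$. By (a) and (8), they are pairwise disjoint and avoid the sink. Both $o_u+v_u$ and $o_u+e^{-\theta}v_u$ are interior to $\rho^{-1}B_u$.

From a sufficiently large index $u_1$ on, the points lie where $h_2$ is a homothety. From that index on we omit the factor $e^{-\theta}$ in (6). The map $h_2$ now supplies this factor, so (7) and (8) remain valid. Thus the true orbit of $o_{u_1}+v_{u_1}$ converges to the sink and avoids $B_t,\dots,B_{u_1-1}$.

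*Removing the jumps.* Only these finitely many discs will be used. For large $n$, their tubes of length $T$ for $Z_n$ are pairwise disjoint, and $Z_n=Y_n$ near each tube.

The orbit of $x_n$ meets $\rho^{-1}B_t$. By (H), we can connect it to the point at time $T+1$ on the orbit of $o_t+e^{-\theta}v_t$. From there, the next tube it enters is the one over $B_{t+1}$, and it enters through $\rho^{-1}B_{t+1}$. The field has not been changed near that tube, so (H) applies again with the same constants.

Continue up to $B_{u_1-1}$. The orbit of $x_n$ then passes close to $o_{u_1}+v_{u_1}$. For large $n$, it afterwards avoids all the tubes and converges to the continuation of the sink.

The tubes are disjoint, so the resulting field is within $2\varepsilon+o(1)$ of $Y$. The perturbations of $Y_n$ avoid the backward orbit of $x_n$, which therefore still lies in the unstable manifold of the continuation of $\gamma$. Since $\varepsilon$ was arbitrary, Theorem 2 is proved. ∎
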